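\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf 1}
\newcommand{\La}{\Lambda}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
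\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\pr}{\mathfrak p}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\dz}{\det\nolimits_\zeta}
\newcommand{\dtwo}{\det\nolimits_2}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Abelian Higgs measure and multi-vortices]
{The Abelian Higgs measure at low temperature:\\ concentration, fluctuations and the law of the vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalized Abelian Higgs measure of degree $N$ on a two-dimensional torus, at or near self-dual coupling, with the ultraviolet cutoff removed. We prove that in the low-temperature limit it concentrates on the manifold of $N$-vortex solutions and has Gaussian fluctuations in the normal directions. We identify the limiting law of the vortices: it is the $L^2$ volume of the moduli space divided by the determinant of a single scalar magnetic Schr\"odinger operator. We also prove the multi-instanton formula for the weight of the sector, including its constant.
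\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations and implications of the main results}

Seong, Shen and Sosoe \cite{SSS} studied the one-dimensional sine--Gordon measure in a fixed homotopy class at low temperature. They obtained concentration near multi-solitons, Gaussian fluctuations, and the law of the soliton centers. They proposed the same program for the Abelian Higgs, Ginzburg--Landau and Yang--Mills models. We carry it out for the Abelian Higgs model, as a continuum quantum field theory in finite volume.

Let $\T=\R^2/(\ell\Z)^2$ have area $V=\ell^2$. Fix a Hermitian line bundle of degree $N$ over $\T$ and a unitary connection $\nabla$ with $[\nabla_1,\nabla_2]=-iB_0$, where $B_0=2\pi N/V$. For a real vector field $A$, put
\[
D_A=(D_1,D_2)=\nabla-iA,\qquad B=B_0+\curl A,\qquad H_A=-D_1^2-D_2^2 .
\]
The energy of $A$ and a section $\phi$ is
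\[
E_\lambda(A,\phi)=\frac12\int_\T\Big(B^2+|D_A\phi|^2+\frac\lambda4(1-|\phi|^2)^2\Big).
\]
It is invariant under the gauge transformations $(A,\phi)\mapsto(A+\nabla g,e^{ig}\phi)$, where $e^{ig}:\T\to S^1$. By complex conjugation we may take $N\ge0$. Throughout the paper we assume the Bradlow condition $V>4\pi N$. We use three classical facts.

\begin{itemize}
\item[(i)] With $\bar D=D_1+iD_2$, the Bogomolny identity reads
\begin{equation}\label{bog}
E_1(A,\phi)=\pi N+\tfrac12\big\|B-\tfrac12(1-|\phi|^2)\big\|_{L^2}^2+\tfrac12\|\bar D\phi\|_{L^2}^2 .
\end{equation}
A pair for which both squares vanish is called an \emph{$N$-vortex}.

\item[(ii)] Let $M_N$ be the space of gauge classes of $N$-vortices. Taking the zeros of $\phi$, with multiplicity, is a diffeomorphism from $M_N$ onto the complex manifold $\mathrm{Sym}^N\T$ \cite{Br,WY,GP}. The space $M_0$ is a point.

\item[(iii)] The $L^2$ norm of variations orthogonal to the gauge orbit is a Riemannian metric on $M_N$ \cite{Sa,MS}. We denote its volume measure by $\vol$.
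\end{itemize}

The Abelian Higgs measure $\rho^N_\eps$ is formally proportional to $e^{-E_\lambda/\eps}\,dA\,d\phi$. Its samples are distributions, and its definition requires renormalization. Here is an informal version of our results. The precise statements are Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\begin{theorem}
Let $\lambda=1$ and $\eps\to0$.
\begin{itemize}
\item[(1)] Under $\rho^N_\eps$, we have $(A,\phi)\approx(\text{random $N$-vortex})+\eps^{1/2}\cdot(\text{Gaussian field})$.
\item[(2)] The law of the random vortex converges to the normalization of the measure
\[
\frac{\dz(1-\Delta)}{\dz\big(H_A+\frac12+\frac12|\phi|^2\big)}\,d\vol\qquad\text{on }M_N .
\]
\item[(3)] The weight of the sector $N$ relative to the sector $0$ is asymptotic to $(2\pi\eps)^{-N}e^{-\pi N/\eps}$ times the total mass of this measure.
\end{itemize}
\end{theorem}

We point out some consequences.

\begin{itemize}
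\item[(i)] All points of $M_N$ have the same energy, so a large deviation principle cannot determine the law of the vortices. Manton's statistical mechanics of vortices \cite{Ma,SM} uses the measure $\vol$. We derive the law from the field theory and find the factor by which $\vol$ must be multiplied.

\item[(ii)] The fluctuations of $A$ and $\phi$ are coupled, and their Hessian has a kernel. Nevertheless their total contribution reduces to one scalar operator, which has no kernel.

\item[(iii)] In \cite{SSS} the collision region is discarded and the centers become independent. Here the limit law charges all of $M_N$, and the centers repel each other quadratically.
\end{itemize}

\subsection{Main results}

We first define the measure. We use the Coulomb gauge
\[
\dv A=0,\qquad A=a+\alpha,\qquad \int_\T\alpha=0,\qquad a\in\F:=[-\pi/\ell,\pi/\ell)^2 .
\]
These conditions fix the gauge up to a constant phase of $\phi$. Fix any $s\in(0,1)$, and let $\X$ be the Hilbert space of pairs $X=(A,\phi)\in H^{-s}$ with $\dv A=0$. Let $da$ be Lebesgue measure for the $L^2(\T)$ norm on constant fields. Let $\gamma^{\rm YM}_\eps$ be the centered Gaussian measure with covariance $\eps(-\Delta)^{-1}$ on divergence-free fields of mean zero. We write $A_\La$ for the projection of $A$ onto the frequencies $|p|\le\La$.

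For smooth $A$, let $\gamma_{\eps,A}$ be the centered circular Gaussian measure on sections with covariance $2\eps(H_A+1)^{-1}$. Its formal normalizing constant is $\dz(H_A+1)^{-1}$, where $\dz$ is the zeta-regularized determinant. Put
\[
c_t=\int_t^\infty\frac{e^{-u}}{4\pi u}\,du,\qquad
[|\phi|^2]_t=|\phi|^2-2\eps c_t,\qquad
[|\phi|^4]_t=|\phi|^4-8\eps c_t|\phi|^2+8\eps^2c_t^2 .
\]
For $k=2,4$, the limit
\[
I_k(\phi)=\lim_{t\to0}\int_\T\big[|e^{-t(H_A+1)/2}\phi|^k\big]_t
\]
exists in $L^2(\gamma_{\eps,A})$; see Subsection \ref{SS:wick}. With $\sigma_\La=\frac1{2\pi}\log\La$, define
\begin{gather}
Y_\La=\frac1\eps\Big(\frac\lambda8(V-2I_2+I_4)-\frac12I_2\Big)-\frac{\sigma_\La}2I_2,\label{defY}\\
\nu^N_{\eps,\La}(dA,d\phi)=\frac{e^{-VB_0^2/(2\eps)}\,e^{-Y_\La(\phi)}}{\dz(H_{A_\La}+1)}\;
\gamma_{\eps,A_\La}(d\phi)\,\gamma^{\rm YM}_\eps(d\alpha)\,\ind_\F(a)\,da .\label{defnu}
\end{gather}
Let $Z^N_{\eps,\La}$ be the total mass of \eqref{defnu}. The treatment of $\phi$ is gauge covariant, and the counterterms depend neither on $N$ nor on $\ell$.

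We work in the critical window
\[
\lambda=1+\kappa\eps,\qquad\kappa\in\R\text{ fixed}.
\]
Let $\M\subset\X$ be the set of $N$-vortices with $\dv A=0$, and put $\M_0=\M\cap\{a\in\F\}$. Then $\M$ is a manifold of dimension $2N+1$, and $M_N$ is the quotient of $\M_0$ by constant phases.

\begin{theorem}\label{T1}
For all small $\eps>0$, the limits
\[
\rho^N_\eps=\lim_{\La\to\infty}\frac{\nu^N_{\eps,\La}}{Z^N_{\eps,\La}}\quad\text{(weakly on $\X$)},\qquad
\mathcal Z^N_\eps=\lim_{\La\to\infty}\frac{Z^N_{\eps,\La}}{Z^0_{\eps,\La}}\in(0,\infty)
\]
exist. There is $c>0$ such that, for every $\varrho\in(0,1]$,
\[
\limsup_{\eps\to0}\eps\log\rho^N_\eps\big(\dist_\X(X,\M)\ge\varrho\big)\le-c\varrho^2 .
\]
\end{theorem}

For $m=(A,\phi)\in\M$, define the gauge invariant weight
\begin{equation}\label{defW}
\W(m)=\exp\Big(-\frac\kappa2\int_\T B^2\Big)\,\frac{\dz(1-\Delta)}{\dz\big(H_A+\frac12+\frac12|\phi|^2\big)} .
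\end{equation}
Let $\varsigma_N$ be the probability measure on $M_N$ proportional to $\W\,d\vol$, and let $\tilde\varsigma_N$ be its lift to $\M_0$ with uniform phase. For $X$ near $\M_0$, let $\pr(X)$ be the nearby point of $\M$ such that $X-\pr(X)$ is $L^2$-orthogonal to $T_{\pr(X)}\M$ (Lemma \ref{L:tube}). Elsewhere put $\pr(X)=0$. Let $\LL_m$ be the Hessian of $E_1$ at $m$ in the Coulomb gauge. Let $\mu_m$ be the centered Gaussian measure on the normal space at $m$ with covariance $\LL_m^{-1}$.

\begin{theorem}\label{T2}
For every bounded continuous function $G$ on $\X\times\X$,
\[
\lim_{\eps\to0}\int G\Big(\pr(X),\frac{X-\pr(X)}{\sqrt\eps}\Big)\rho^N_\eps(dX)
=\iint G(m,v)\,\mu_m(dv)\,\tilde\varsigma_N(dm).
\]
\end{theorem}

We call the zeros of the Higgs component of $\pr(X)$ the \emph{vortex centers} of $X$.

\begin{theorem}\label{T3}
\begin{itemize}
\item[(i)] As $\eps\to0$, the law of the vortex centers converges to $\varsigma_N$. If the centers are labeled at random, the density of the limit on $\T^N$ is bounded above and below by positive multiples of $\prod_{i<j}\dist(z_i,z_j)^2$.
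\item[(ii)] As $\eps\to0$,
\[
\mathcal Z^N_\eps=(1+o(1))\,\frac{e^{-\pi N/\eps}}{(2\pi\eps)^N}\int_{M_N}\W\,d\vol .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Adding a constant to $\sigma_\La$ multiplies $\W$ by a power of $\exp\int|\phi|^2$, with the same proof. Since $\int|\phi|^2=V-4\pi N$ on $\M$, the law $\varsigma_N$ does not depend on the finite part of the mass renormalization.
\end{remark}

\begin{remark}
Unlike in \cite{SSS}, the volume is fixed as $\eps\to0$. We also do not study how the determinant in \eqref{defW} varies over $M_N$.
\end{remark}

The main obstacle is that \eqref{defnu} is not given by a density with respect to one Gaussian measure, because the law of $\phi$ depends on $A$ at all frequencies. We couple the Higgs fields for different $A$ through a common white noise. This lets us replace the continuum measure by a model whose cutoff is a power of $1/\eps$, with errors that are negligible even relative to $e^{-\pi N/\eps}$ (Section \ref{S:UV}). In that model every divergence is a power of $\log(1/\eps)$, and Laplace's method follows from Gaussian isoperimetry (Sections \ref{S:conc} and \ref{S:coord}). Section \ref{S:loop} evaluates the resulting determinant.

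\subsection{Related literature}

\subsubsection{Gibbs measures and soliton manifolds}
Laplace's method for Gaussian integrals with a manifold of minimizers is due to Ellis and Rosen \cite{ER}. Gess, Seong and Tsatsoulis \cite{GST} obtained the low-temperature expansion of the $\Phi^4_2$ measure around its isolated minimizers. After \cite{SSS}, concentration and central limit theorems were proved in \cite{GL} for Ginzburg--Landau measures in a homotopy class, in a joint limit of small core size and very low temperature.

\subsubsection{The Abelian Higgs measure}
The two-dimensional theory was constructed by Brydges, Fr\"ohlich and Seiler \cite{BFS}. We follow their order of limits, and we combine the diamagnetic inequality with Nelson's argument as they did. More recent approaches include \cite{CC,BC,He}. The closest result to ours is by Barashkov, Chandra, Chevyrev, Koller and Mohamed \cite{BCCKM}, who construct the measure on the torus variationally and prove a large deviation principle in the semiclassical limit. Theorems \ref{T2} and \ref{T3} lie beyond the precision of such a principle. For pure Yang--Mills theory on surfaces, the semiclassical limit is studied by Dang and Nohra \cite{DN}.

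\subsubsection{Vortex gases and instantons}
The gas of vortices with weight $\vol$ was introduced by Manton \cite{Ma}; see \cite{SM} for the torus. The potential $\int(1-|\phi|^2)^2$ on the moduli space appears in Stuart's work on the dynamics near self-dual coupling \cite{St}. Vortices are also the instantons of the $(1+1)$-dimensional theory. Formulas of the type of Theorem \ref{T3}(ii) are formally derived in physics \cite{Co}, and the one-instanton determinant has been computed numerically \cite{BD}. The factorization in Lemma \ref{L:lin} goes back to Weinberg \cite{We}. Cancellations between determinants in self-dual backgrounds are familiar at a formal level \cite{DD}.

\section{Notations and preliminaries}

\subsection{Notations}

Constants may depend on $\ell,N,\kappa,s$. We take $\eps$ small, so that $\lambda\in[\frac12,2]$. The bracket $\jb{\cdot,\cdot}$ is the real $L^2$ inner product. We write $S_p$ for the Schatten classes and $\dtwo$, $\det_3$ for the regularized determinants \cite{Si3}. Traces and determinants of complex-linear operators on sections are complex. Those of operators on pairs are real.

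Let $P_c$ be the projection onto constants, and put $\Delta_c=-\Delta+P_c$. Put
\[
R=(H_0+1)^{-1},\qquad J_t=e^{-t(H_0+1)/2},\qquad \J(A,\phi)=(A_\La,J_{\La^{-2}}\phi).
\]
By Weyl's law, $R^\beta\in S_p$ whenever $\beta p>1$. Let $\HH=\X\cap H^1$, with norm
\[
\|X\|_\HH^2=\jb{A,\Delta_cA}+\jb{\phi,(H_0+1)\phi}.
\]
Then $0\le\J\le1$ on $\HH$, and $\|\J X\|_\infty\les(\log\La)^{1/2}\|X\|_\HH$. Let $\gamma$ be the centered Gaussian measure on $\X$ with Cameron--Martin space $\HH$, and let $\gamma_\eps$ be its image under multiplication by $\sqrt\eps$.

\subsection{Gaussian estimates}

We use the following standard facts \cite{Le,Si1}. If $Y$ is a Banach-valued Gaussian polynomial of degree at most $4$, then
\begin{equation}\label{chaos}
\PP\big(\|Y\|>y\,\|Y\|_{L^2(\PP)}\big)\le Ce^{-c\sqrt y}.
\end{equation}
If $Y$ is scalar, its Cameron--Martin gradient satisfies $\E\|\nabla Y\|^2\le4\E Y^2$. If $\gamma(\Omega)\ge\frac12$ and $d_\Omega(w)=\inf\{\|h\|_\HH:w-h\in\Omega\}$, then Borell's inequality gives
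\begin{equation}\label{borell}
\gamma(d_\Omega>y)\le e^{-y^2/2}.
\end{equation}
If $w$ is centered Gaussian with covariance at most $M$ times that of $\gamma$, then
\begin{equation}\label{sup}
\PP(\|\J w\|_\infty>y)\le\La^C\exp\Big(-\frac{cy^2}{M\log\La}\Big).
\end{equation}

There is a constant $\sigma_*$ such that
\begin{equation}\label{sigma}
\frac1V\sum_{0<|p|\le\La}\frac1{|p|^2}=\sigma_\La+\sigma_*+O(\La^{-1}),\qquad
\frac1V\sum_{p\ne0}\frac{e^{-u|p|^2}}{|p|^2}=c_u+\sigma_*+o(1)\quad(u\to0).
\end{equation}
The second formula follows by averaging the first against $-d(e^{-u\La^2})$. Let $C^{-\theta}=B^{-\theta}_{\infty,\infty}$ with $\theta=\frac1{10}$. By \eqref{sigma} and the usual estimates for Wick squares \cite{DPD}, for $\La\le\La'\le2\La$ and $a\in\F$,
\begin{equation}\label{square}
\int\Big(\|A_\La-A_{\La'}\|_{C^{-\theta}}^2+\big\||A_\La|^2-|A_{\La'}|^2+\eps(\sigma_{\La'}-\sigma_\La)\big\|_{C^{-\theta}}^2\Big)d\gamma^{\rm YM}_\eps\les\La^{-c}.
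\end{equation}

We need Nelson's argument with explicit dependence on the constants.

\begin{lemma}\label{L:nelson}
Let $Y$ and $Y_t$, $0<t\le\frac12$, be Gaussian polynomials of degree at most $4$. Suppose that $\|Y-Y_t\|_{L^2}\le Mt^c$ and $Y_t\ge-M\log^2t$, where $M\ge2$. Then $\E e^{-2Y}\le\exp(CM\log^2M)$.
\end{lemma}

\begin{proof}
Taking $t=e^{-j}$ in \eqref{chaos} gives $\PP(Y<-Mj^2-M)\le C\exp(-c'e^{c'j})$. Hence $\E e^{-2Y}\le C\sum_{j\ge0}\exp(CM(j+1)^2-c'e^{c'j})$. The terms with $j>C\log M$ have a bounded sum.
\end{proof}

\subsection{Regularized determinants}

For smooth $A$ and smooth real $g$, the heat trace expansion \cite{Gi} reads
\begin{equation}\label{heat}
\Tr e^{-u(H_A+g)}=\frac V{4\pi u}-\frac1{4\pi}\int g+O(u)\qquad(u\to0).
\end{equation}
For a strictly positive operator $\mathsf L$, put $\ld_u(\mathsf L)=-\int_u^\infty\Tr e^{-v\mathsf L}\,\frac{dv}v$. An eigenvalue equal to $1$ contributes $-4\pi c_u$. We write $\doteq$ for equality up to $o(1)$ as $u\to0$. If $H_A+1+g>0$, then \eqref{heat} and the Mellin transform give
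\begin{equation}\label{ldzeta}
\ld_u(H_A+1+g)-\ld_u(H_A+1)\doteq\log\frac{\dz(H_A+1+g)}{\dz(H_A+1)}+c_u\int g .
\end{equation}

\begin{lemma}\label{L:ld}
Let $\mathsf L>0$ satisfy $\Tr e^{-v\mathsf L}\les1/v$. Let $U$ be bounded and self-adjoint, with $\mathsf L+U>0$. Then
\[
\ld_u(\mathsf L+U)-\ld_u(\mathsf L)\doteq\log\dtwo(1+\mathsf L^{-1}U)+\Tr(U\mathsf L^{-1}e^{-u\mathsf L}).
\]
\end{lemma}

\begin{proof}
Put $\mathsf L_y=\mathsf L+yU$ for $y\in[0,1]$. Then $\partial_y\ld_u(\mathsf L_y)=\int_u^\infty\Tr(Ue^{-v\mathsf L_y})dv$. By Duhamel's formula, $\|e^{-v\mathsf L_y}-e^{-v\mathsf L}\|_{S_1}\les e^{-cv}$. Thus the difference between the left side and the last trace converges to $\int_0^1\Tr U(\mathsf L_y^{-1}-\mathsf L^{-1})dy=\log\dtwo(1+\mathsf L^{-1}U)$.
\end{proof}

\section{Geometry of the multi-vortex manifold}

\subsection{The linearized vortex equations}

Let $m=(A,\phi)$ be a vortex. For a variation $(\beta,\psi)$, not necessarily in the Coulomb gauge, and a real function $g$, put
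\[
\cS(\beta,\psi)=\big(\curl\beta+\re(\bar\phi\psi),\ \bar D\psi-i(\beta_1+i\beta_2)\phi\big),\qquad
\cG g=(\nabla g,ig\phi).
\]
These are the linearized vortex equations and the infinitesimal gauge action. Put
\[
\sG=-\Delta+|\phi|^2,\qquad \sH=\bar D\bar D^*+|\phi|^2=H_A+\tfrac12+\tfrac12|\phi|^2,\qquad \sT=\sG\oplus\sH .
\]
Here we used $\bar D\bar D^*=H_A+B$. Since $\int|\phi|^2=V-4\pi N>0$ and $H_A\ge0$, both $\sG$ and $\sH$ are strictly positive.

\begin{lemma}\label{L:lin}
We have $\cS\cG=0$, $\cG^*\cG=\sG$ and $\cS\cS^*=\sT$. The space $\cN=\ker\cS\cap\ker\cG^*$ has real dimension $2N$. The operator $\cS^*\cS+\cG\cG^*$ is the sum of $(-\Delta)\oplus H_A$ and a multiplication operator whose $\beta\beta$ block is $|\phi|^2$.
\end{lemma}

\begin{proof}
Identify $\beta$ with $\beta_1+i\beta_2$, and put $\partial=\partial_1-i\partial_2$ and $\bar\partial=\partial_1+i\partial_2$. Consider
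\[
\mathcal D(\beta,\psi)=(-i\partial\beta+\bar\phi\psi,\ \bar D\psi-i\phi\beta),\qquad
\mathcal D^*(g,\chi)=(-i\bar\partial g+i\bar\phi\chi,\ \phi g+\bar D^*\chi).
\]
The imaginary part of the first component of $\mathcal D$ is $\cG^*$, and the remaining components form $\cS$. Since $\bar D\phi=0$, the off-diagonal terms of $\mathcal D\mathcal D^*$ cancel, and $\mathcal D\mathcal D^*=\sG\oplus\sH$ with $\sG$ acting on complex functions. This gives the three identities and shows that $\mathcal D$ is onto. Its complex index is that of $\bar D$, which is $N$. In $\mathcal D^*\mathcal D$ the first-order off-diagonal terms cancel by the Leibniz rule, which gives the last claim.
\end{proof}

Let $S=S_m$ be the restriction of $\cS$ to $\dv\beta=0$. Let $\M_1$ be the set of $m\in\M$ whose constant part $a$ is within $L^2$-distance $3$ of $\overline\F$.

\begin{lemma}\label{L:gap}
\begin{itemize}
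\item[(i)] $\M$ is a smooth manifold of dimension $2N+1$, embedded in every Sobolev space, and $\M_1$ is compact. The operator $S_m$ is onto, $T_m\M=\ker S_m$, and $\LL_m=S_m^*S_m$.
\item[(ii)] If $X\in\HH$ has constant part within $L^2$-distance $1$ of $\F$, then
\[
E_1(X)\ge\pi N+c\min\big(1,\dist_\HH(X,\M_1)^2\big).
\]
\item[(iii)] The set $\M\cap\{a\in\partial\F\}$ has zero volume in $\M$.
\end{itemize}
\end{lemma}

\begin{proof}
Every variation can be made divergence-free by adding some $\cG g$, with $g$ unique up to a constant. So $S_m$ is onto and $\dim\ker S_m=2N+1$. The vortex equations define a smooth map from $\HH$ to $L^2$, which is therefore a submersion along $\M$. The same holds in higher Sobolev spaces, and solutions are smooth by elliptic regularity. The formula for $\LL_m$ follows from \eqref{bog}.

Suppose that $E_1(X_n)\to\pi N$ and that the constant parts are bounded. Then $A_n$ is bounded in $H^1$, and $\phi_n$ is bounded in $L^4$ and hence in $H^1$. A subsequence converges in $L^4$. By \eqref{bog}, $\curl A_n$ and $(\nabla_1+i\nabla_2)\phi_n$ then converge in $L^2$. So the subsequence converges in $\HH$ to a point of $\M$. This proves compactness, and it reduces (ii) to a neighborhood of $\M$. There (ii) follows from \eqref{bog} and the submersion property.

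For $N\ge1$ and $e\in\R^2$, the covariant infinitesimal translation $(Be^\perp,e\cdot D_A\phi)$, with $e^\perp=(-e_2,e_1)$, lies in $\ker\cS$. Its first component has mean $B_0e^\perp$. Thus $m\mapsto a$ is a submersion, which proves (iii). For $N=0$, every vortex has $a\in(2\pi/\ell)\Z^2$.
\end{proof}

\subsection{Tangential and normal coordinates}

Let $P_m$ be the $L^2$-orthogonal projection onto $T_m\M$. It extends to $\X$ because tangent vectors are smooth. Let $dm$ be the volume measure of $\M$ induced by the $L^2$ norm.

\begin{lemma}\label{L:tube}
Let $\delta_0>0$ be small. For $X$ close enough to $\M_1$ in $\X$, there is a unique $\pr(X)\in\M$ with $\|X-\pr(X)\|_\X\le\delta_0$ and $P_{\pr(X)}(X-\pr(X))=0$. The map $\pr$ has bounded first and second derivatives, and $D\pr(m)=P_m$. As $\eps$ and $\dist_\X(X,\M_1)$ tend to $0$,
\begin{equation}\label{FP}
\int_{\{m\in\M:\,\|X-m\|_\X\le\delta_0\}}e^{-\|P_m(X-m)\|_{L^2}^2/(2\eps)}\,dm=(2\pi\eps)^{N+\frac12}(1+o(1)).
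\end{equation}
\end{lemma}

\begin{proof}
The domain of integration lies in a small coordinate ball. Choose an orthonormal frame $(e_i(m))$ there. In this frame the map $m\mapsto y=(\jb{e_i(m),X-m})_i$ has differential $-\mathrm{Id}+O(\|X-m\|_\X)$. The inverse function theorem gives the claims on $\pr$. The change of variables $m\mapsto y$ gives \eqref{FP}.
\end{proof}

\section{Gaussian measures associated with magnetic Schr\"odinger operators}

\subsection{Schatten class estimates}

In this section $A$ is smooth and divergence-free, and $f$ is smooth and real. Put
\[
W=2iA\cdot\nabla+f,\qquad K_1=R^{1/2}(2iA\cdot\nabla)R^{1/2},\qquad K_2=R^{1/2}fR^{1/2},\qquad K=K_1+K_2 .
\]
When $f=|A|^2$ we have $H_0+W=H_A$, and we write $K=K_A$. For $M\ge2$, consider the convex set
\[
\mathcal K_M=\{K=K^*:\ 1+K\ge M^{-1},\ \|K\|_{S_3}\le M\}.
\]

\begin{lemma}\label{L:schatten}
We have $\|K_1\|_{S_3}\les\|A\|_{C^{-\theta}}$ and $\|K_2\|_{S_{3/2}}\les\|f\|_{C^{-\theta}}$. Let $M=C(1+\|A\|_\infty)^2$ and $\mu\in[\frac12,1]$. Then $K_A+(\mu-1)R$ and $J_tK_AJ_t$ belong to $\mathcal K_M$, and
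\begin{equation}\label{JKJ}
\|K_A-J_tK_AJ_t\|_{S_3}\les Mt^{1/6}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla R^{1/2}$ is bounded, $\|K_1\|_{S_{5/2}}\les\|A\|_\infty$ and $\|K_2\|_{S_{5/4}}\les\|f\|_\infty$. Suppose that $A$ and $f$ have frequencies of size $2^k$. Then $A=\nabla^\perp g$ and $f=\dv h$, with $\|g\|_\infty\les2^{-k}\|A\|_\infty$ and $\|h\|_\infty\les2^{-k}\|f\|_\infty$. We integrate by parts in $\int\bar\psi A\cdot\nabla\psi'$ and $\int f\bar\psi\psi'$. The second derivatives that appear form the constant $[\nabla_1,\nabla_2]$. Hence the operator norms of $K_1$ and $K_2$ are $O(2^{-k}\|A\|_\infty)$ and $O(2^{-k}\|f\|_\infty)$. By H\"older's inequality, their norms in $S_3$ and $S_{3/2}$ gain a factor $2^{-k/6}$. Summing over Littlewood--Paley blocks proves the first claim.

The second claim follows from $H_0\le2H_A+2\|A\|_\infty^2$ and $1+J_tK_AJ_t=1-J_t^2+J_t(1+K_A)J_t$. Finally, $K_A$ is $R^{1/2}$ times an operator of norm $O(M)$, and $\|(1-J_t)R^{1/2}\|_{S_3}\les t^{1/6}$. This gives \eqref{JKJ}.
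\end{proof}

\subsection{Expansion of the determinant}

By Mehler's formula, $e^{-uH_0}(x,y)$ is a sum over the straight segments from $y$ to $x$ in $\T$. A segment with displacement $z\in\R^2$ contributes its parallel transport times
\[
k_u(z)=\frac{B_0}{4\pi\sinh(B_0u)}\exp\Big(-\frac{B_0}4\coth(B_0u)|z|^2\Big).
\]
For $N=0$ this is the planar heat kernel $h_u$. Applying $\nabla$ in $x$ replaces $k_u$ by $\tilde k_u=\nabla_zk_u-\frac i2B_0z^\perp k_u$. In particular, the functions
\[
e^{-uH_0}(x,x)-\frac1{4\pi u}\qquad\text{and}\qquad j_u(x)=(2i\nabla e^{-uH_0})(x,x)
\]
are bounded in $C^1$, uniformly in $u>0$. Let $\omega$ and $j$ be their integrals against $e^{-u}du$.

Put
\[
\Phi(K_1,K_2)=\log\det\nolimits_3(1+K)-\Tr K_1K_2-\tfrac12\Tr K_2^2 .
\]
Since $d\log\det_3(1+K)=\Tr(K^2(1+K)^{-1}dK)$, this function is $CM^3$-Lipschitz in $S_3\times S_{3/2}$ on the set where $K\in\mathcal K_M$ and $\|K_2\|_{S_{3/2}}\le M$.

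\begin{lemma}\label{L:det}
There is a quadratic form $\Pi=\Pi^N$ such that, whenever $1+K>0$,
\begin{equation}\label{detexp}
\log\frac{\dz(H_0+1+W)}{\dz(H_0+1)}=\int(\omega f+j\cdot A)+\Pi(A)+\Phi(K_1,K_2).
\end{equation}
It satisfies $|\Pi(A)|\les\sum_p\log(2+|p|)\,|\hat A_p|^2$. Moreover, the constants
\[
b^N_\La=\int\Pi^N(\alpha_\La)\,\gamma_\eps^{\rm YM}(d\alpha)
\]
are $O(\eps\log^2\La)$, and $b^N_\La-b^0_\La$ converges as $\La\to\infty$ to a limit of size $O(\eps)$.
\end{lemma}

\begin{proof}
Let $R_r=(H_0+r)^{-1}$. Define $K_{1,r}$, $K_{2,r}$ and $\Phi_r$ with $R_r$ in place of $R$, and put $q_r(A)=\Tr(R_rK_{1,r}^2)$.

\smallskip
\emph{Step 1: the form $q_r$.} We have
\[
q_r(A)=-4\sum_{i,k}\iint A_i(y)(\nabla_iR_r^2)(y,x)\,A_k(x)(\nabla_kR_r)(x,y)\,dx\,dy .
\]
Insert $R_r=\int_0^\infty e^{-ru}e^{-uH_0}du$ and $R_r^2=\int_0^\infty ue^{-ru}e^{-uH_0}du$, and expand in segments. If the two segments are not reverses of each other, one has length at least $\ell/2$. By Schur's test, such pairs contribute $O(e^{-c\sqrt r})\|A\|_{L^2}^2$. In the other pairs the parallel transports cancel. On $\R^2$ we have
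\[
\|\nabla h_u\|_1\les u^{-\frac12},\quad\|\nabla h_u\|_\infty\les u^{-\frac32},\quad
\|\tilde k_u-\nabla h_u\|_1\les u^{\frac12},\quad\|\tilde k_u-\nabla h_u\|_\infty\les u^{-\frac12}.
\]
We use the $L^1$ bounds for $\nabla R_r$ and the $L^\infty$ bounds for $\nabla R_r^2$. Replacing $\tilde k_u$ by $\nabla h_u$ then costs $O(r^{-2})\|A\|_{L^2}^2$. The remaining expression is diagonal in Fourier variables. Since $\dv A=0$, we obtain for $r\ge1$, with orthonormal Fourier coefficients,
\begin{gather}
q_r(A)=\frac1r\sum_p\chi\Big(\frac{|p|}{\sqrt r}\Big)|\hat A_p|^2+O(r^{-2})\|A\|_{L^2}^2,\label{qr}\\
\chi(y)=\frac1{\pi^2}\int_{\R^2}\frac{k_2^2\,dk}{(|k|^2+1)^2\,((k_1+y)^2+k_2^2+1)} .\notag
\end{gather}
The function $\chi$ is bounded and Lipschitz, and $\chi(0)=\frac1{4\pi}$. Therefore
\[
\Pi(A):=\int_1^\infty\Big(\frac{\|A\|_{L^2}^2}{4\pi r}-q_r(A)\Big)dr
\]
converges and satisfies the stated bound.

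\smallskip
\emph{Step 2: the expansion.} Let $g(r)=\log\dz(H_0+r+W)-\log\dz(H_0+r)$. The resolvent expansion gives
\[
g'(r)=\Tr\big((H_0+r+W)^{-1}-R_r\big)=-\Tr(R_r^2W)+q_r(A)+\partial_r\Phi_r .
\]
As $r\to\infty$, we have $\Phi_r\to0$. By \eqref{heat}, $g(r)=-\frac{\log r}{4\pi}\int(f-|A|^2)+o(1)$. Also,
\[
\int_1^r\Tr(R_y^2W)\,dy=\frac{\log r}{4\pi}\int f+\int(\omega f+j\cdot A)+o(1).
\]
Integrating $g'$ from $1$ to $r$ and letting $r\to\infty$ proves \eqref{detexp}.

\smallskip
\emph{Step 3: the constants.} Let $(e_p)$ be a real trigonometric orthonormal basis of the divergence-free fields, with $e_p$ of frequency $|p|$. Then $b^N_\La=\eps\sum_{0<|p|\le\La}|p|^{-2}\Pi^N(e_p)=O(\eps\log^2\La)$. The main term of \eqref{qr} does not depend on $N$, so $|q^N_r(e_p)-q^0_r(e_p)|\les r^{-2}$. By Lemma \ref{L:schatten}, we also have $q_r(e_p)\le\|R\|_{S_3}\|K_1\|_{S_3}^2\les|p|^{-2\theta}$ in each sector. The difference is thus $O(r^{-3/2}|p|^{-\theta/2})$. Hence $|\Pi^N(e_p)-\Pi^0(e_p)|\les|p|^{-\theta/2}$, which proves the last claim.
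\end{proof}

\subsection{Wick powers}\label{SS:wick}

Let $\phi$ be a smooth centered circular Gaussian section with variance $2\eps c_t+v(x)$. In terms of its own Wick powers,
\begin{equation}\label{rewick}
[|\phi|^2]_t=\wick{|\phi|^2}+v,\qquad [|\phi|^4]_t=\wick{|\phi|^4}+4v\,\wick{|\phi|^2}+2v^2 .
\end{equation}
If two such fields are jointly circular with cross-covariance $C(x,y)$, their Wick squares have covariance $|C|^2$ and their Wick fourth powers have covariance $4|C|^4$. Consequently, the $L^2(\PP)$ distance between the integrals of \eqref{rewick} is controlled by the differences of the covariance kernels in $L^4(\T\times\T)$ and of the functions $v$ in $L^2(\T)$.

The Feynman--Kac--It\^o formula \cite{Si2} gives the diamagnetic inequality $|e^{-uH_A}(x,y)|\le e^{u\Delta}(x,y)$. In particular, the kernel of $\int_0^te^{-uH_A}du$ has $L^4$ norm $O(t^{1/4})$, uniformly in $A$. Since $\dv A=0$, the integral of $A$ along a Brownian bridge of duration $u\le1$ and displacement $z$ has first absolute moment $O(\|A\|_\infty(\sqrt u+|z|))$. Hence
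\[
|e^{-uH_A}(x,x)-e^{-uH_0}(x,x)|\les u^{-1}\min(1,\sqrt u\|A\|_\infty),\qquad u\le1 .
\]
For $\mu\in[\frac12,1]$, it follows that
\begin{equation}\label{omegaA}
\omega_{A,\mu}(x):=\int_0^\infty\Big(e^{-\mu u}e^{-uH_A}(x,x)-\frac{e^{-u}}{4\pi u}\Big)du=O\big(\log(2+\|A\|_\infty)\big).
\end{equation}
Let $\gamma_{\eps,A,\mu}$ be the circular Gaussian measure with covariance $2\eps(H_A+\mu)^{-1}$. Under this measure, $I_2$ and $I_4$ exist and are the integrals of \eqref{rewick} with $v=2\eps\omega_{A,\mu}$. The Gaussian change of mass formula, Lemma \ref{L:ld} and \eqref{ldzeta} give
\begin{equation}\label{mass}
\frac{e^{-(\mu-1)I_2/(2\eps)}}{\dz(H_A+1)}\,\gamma_{\eps,A}=\frac{\gamma_{\eps,A,\mu}}{\dz(H_A+\mu)} .
\end{equation}

\begin{lemma}\label{L:apriori}
For $\mu\in[\frac12,1]$ and $\La\ge1/\eps$, we have $\dz(H_A+\mu)\ge c$ and
\[
\int e^{-2Y_\La}d\gamma_{\eps,A,\mu}\le\exp\big(C\eps^{-1}\log^4(\La+\|A\|_\infty)\big).
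\]
\end{lemma}

\begin{proof}
By \eqref{heat} and the diamagnetic inequality,
\[
\log\frac{\dz(H_A+\mu)}{\dz(-\Delta+\mu)}=\int_0^\infty e^{-\mu u}\big(\Tr e^{u\Delta}-\Tr e^{-uH_A}\big)\frac{du}u\ge0 .
\]
Write $Y_\La$ in terms of \eqref{rewick} with $v=2\eps\omega_{A,\mu}$. Approximate it by replacing the Wick powers of $\phi$ by those of $e^{-t(H_A+1)/2}\phi$, keeping $v$ fixed. The approximation is the integral of a quadratic polynomial in $|e^{-t(H_A+1)/2}\phi|^2$ with leading coefficient $\lambda/(8\eps)$. By \eqref{omegaA} and the diamagnetic inequality, Lemma \ref{L:nelson} applies with $M=C\eps^{-1}\log^2(\La+\|A\|_\infty)$.
\end{proof}

We now realize all these Gaussian measures on one probability space. Let $\xi$ be a complex white noise. For $K\in\mathcal K_M$, put
\[
\phi_K=\sqrt{2\eps}\,R^{1/2}(1+K)^{-1/2}\xi,\qquad I_{k,t}(K)=\int_\T[|J_t\phi_K|^k]_t .
\]

\begin{lemma}\label{L:couple}
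The limits $I_{k,0}(K)$ exist in $L^2(\PP)$. For $K,K'\in\mathcal K_M$, $t,t'\in[0,\frac12]$ and $k=2,4$,
\[
\E|I_{k,t}(K)-I_{k,t'}(K')|^2+\E\|\phi_K-\phi_{K'}\|_{H^{-s}}^2\les M^C\big(t+t'+\|K-K'\|_{S_3}\big)^c .
\]
If $K=K_A+(\mu-1)R$, then $\phi_K$ has law $\gamma_{\eps,A,\mu}$ and $I_{k,0}(K)=I_k(\phi_K)$.
\end{lemma}

\begin{proof}
By the resolvent integral for the inverse square root, $K\mapsto(1+K)^{-1/2}-1$ is $M^C$-Lipschitz in $S_3$ on $\mathcal K_M$. Since $R^{(1+s)/2}\in S_2$, this gives the bound on $\phi_K-\phi_{K'}$.

The cross-covariance of $J_t\phi_K$ and $J_{t'}\phi_{K'}$ is $2\eps$ times
\[
J_tRJ_{t'}+J_tR^{1/2}\big((1+K)^{-1/2}(1+K')^{-1/2}-1\big)R^{1/2}J_{t'} .
\]
The first term is within $O((t+t')^{1/4})$ of $R$ in $L^4$. For $t=t'$ its diagonal is $c_t+\omega+O(t)$. For the second term we use two bounds on $R^{3/8}TR^{3/8}$, where $T\in S_3$. By the embedding $H^{1/2}\subset L^4$ in each variable, its kernel has $L^4$ norm at most $C\|R^{1/8}TR^{1/8}\|_{S_2}\les\|T\|_{S_3}$. Next, $R^{9/8}(x,x)$ is bounded, so the Araki--Lieb--Thirring inequality gives $\||g|^{1/2}R^{3/8}\|_{S_3}^2\les\|g\|_{L^{3/2}}$. By duality, the diagonal of $R^{3/8}TR^{3/8}$ has $L^3$ norm $O(\|T\|_{S_3})$. Since $\|(1-J_t)R^{1/8}\|\les t^{1/8}$, the estimate now follows from \eqref{rewick}.

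In the last case, the covariance is $2\eps(H_A+\mu)^{-1}$. The limit of $v/(2\eps)$ is $\omega$ plus the diagonal of the trace class operator $(H_A+\mu)^{-1}-R$, which is $\omega_{A,\mu}$. The two mollifications have cross-covariance converging in $L^4$ to the covariance, so they define the same Wick powers.
\end{proof}

\section{Removal of the ultraviolet cutoff}\label{S:UV}

We call two finite measures $\nu,\nu'$ on $\X$ \emph{$(\eta,\eta')$-close} if
\[
\nu(\Sigma)\le e^\eta\nu'(\Sigma^\eta)+\eta'\quad\text{and}\quad\nu'(\Sigma)\le e^\eta\nu(\Sigma^\eta)+\eta'
\]
for every closed set $\Sigma$, where $\Sigma^\eta$ is its closed $\eta$-neighborhood. Suppose that $\nu,\nu'$ are the laws of $X,X'$ weighted by random variables $\mathsf w,\mathsf w'\ge0$. Suppose also that $\|X-X'\|_\X\le\eta$ and $e^{-\eta}\mathsf w'\le\mathsf w\le e^\eta\mathsf w'$ outside an event of probability $p$. By the Cauchy--Schwarz inequality, the measures are then $(\eta,\eta')$-close with
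\begin{equation}\label{close}
\eta'=\sqrt p\,\max(\|\mathsf w\|_{L^2},\|\mathsf w'\|_{L^2}).
\end{equation}
Put $\hat\nu_\La=e^{b^N_\La}\nu^N_{\eps,\La}$.

\begin{proposition}\label{P:UV}
There are $c,k_0>0$ such that $\hat\nu_\La$ and $\hat\nu_{\La'}$ are $(\La^{-c},e^{-\La^c})$-close whenever $\eps$ is small and $\eps^{-k_0}\le\La\le\La'$. Hence $\hat\nu_\La$ converges weakly to a finite measure $\hat\nu=\hat\nu^N_\eps$, which is close to $\hat\nu_\La$ in the same sense.
\end{proposition}

\begin{proof}
It suffices to treat $\La'\le2\La$ and to sum over dyadic scales, decreasing $c$. Convergence then follows from completeness of the Prokhorov metric.

Sample $a$ uniformly in $\F$, $\alpha$ from $\gamma^{\rm YM}_\eps$, and $\xi$, independently. Put
\[
\mu=1-\eps(\sigma_{\La'}-\sigma_\La)\in[\tfrac12,1],\qquad K=K_{A_\La},\qquad K'=K_{A_{\La'}}+(\mu-1)R .
\]
By \eqref{mass}, up to the common factor $|\F|e^{-VB_0^2/(2\eps)}$, the two measures are the laws of $(A,\phi_K)$ and $(A,\phi_{K'})$ with weights
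\[
\mathsf w=\frac{e^{b^N_\La-Y_\La(\phi_K)}}{\dz(H_{A_\La}+1)},\qquad
\mathsf w'=\frac{e^{b^N_{\La'}-Y_\La(\phi_{K'})}}{\dz(H_{A_{\La'}}+\mu)} .
\]
The same functional $Y_\La$ occurs in both. By Lemma \ref{L:apriori} and \eqref{sup}, both weights have $L^2$ norm at most $\exp(C\eps^{-1}\log^4\La)$.

On frequencies at most $2\La$, the form $\Pi$ has norm $O(\log\La)$. The increment $\alpha_{\La'}-\alpha_\La$ has covariance at most $\La^{-2}$, and $\E\|A_{\La'}\|_{L^2}^2\les\log\La$. Therefore
\[
\big(\Pi(A_{\La'})-b^N_{\La'}\big)-\big(\Pi(A_\La)-b^N_\La\big)
\]
has $L^2(\PP)$ norm $O(\La^{-1}\log^2\La)$. Let $\delta'>0$ be small. By \eqref{chaos}, \eqref{sup} and \eqref{square}, there is an absolute $c_0>0$ with the following property. Outside an event of probability $\exp(-\La^{c})$, with $c=c(\delta')$, this difference and the two norms in \eqref{square} are at most $\La^{-c_0}$, and $\|A_\La\|_\infty+\|A_{\La'}\|_\infty\le\La^{\delta'}$.

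Fix such an $A$. By Lemma \ref{L:schatten}, $K,K'\in\mathcal K_M$ with $M=C\La^{2\delta'}$, and $\|K-K'\|_{S_3}\les\La^{-c_0}$. By Lemma \ref{L:det}, the deterministic parts of $\log\mathsf w$ and $\log\mathsf w'$ differ by $O(M^C\La^{-c_0})$. By Lemma \ref{L:couple}, both $Y_\La(\phi_K)-Y_\La(\phi_{K'})$ and $\|\phi_K-\phi_{K'}\|_{H^{-s}}$ have $L^2(\PP)$ norm $O(\eps^{-1}M^C\La^{-c_1})$, for an absolute $c_1>0$. Choose $\delta'$ small and then $k_0$ large. By \eqref{chaos}, we can apply \eqref{close} with $\eta=\La^{-c}$ and $p=\exp(-\La^c)$. For $k_0$ large, this value of $p$ dominates the norms of the weights.
\end{proof}

Next we regularize the Higgs field as well. For the rest of the paper,
\[
L=\eps^{-\delta},\qquad\La=\eps^{-k_1},\qquad t=\La^{-2},\qquad J=J_t ,
\]
where $\delta>0$ is a small constant and $k_1\ge\max(k_0,2)$ is then chosen large. For smooth $X=(A,\phi)$, define
\begin{align}
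\V(X)&=E_1(X)-\tfrac12\|X\|_\HH^2,\notag\\
\Psi(X)&=\log\frac{\dz(H_A+1)}{\det(1+JK_AJ)}+\frac\kappa8\int(1-|\phi|^2)^2\label{Psi}\\
&\qquad+c_t\int\Big(1+\frac\lambda2-\lambda|\phi|^2\Big)-\frac{\sigma_\La}2\int|\phi|^2+\eps c_tV(\lambda c_t+\sigma_\La).\notag
\end{align}

\begin{proposition}\label{P:approx}
The measure $\hat\nu$ is $(\eps^{3/4},\exp(-\eps^{-1-\delta/2}))$-close to
\begin{equation}\label{tnu}
\tilde\nu(dX)=2\pi\eps\,\ind_\F(a)\,\ind_{\{\|\J X\|_\infty\le L\}}\exp\Big(-\frac{\V(\J X)}\eps-\Psi(\J X)\Big)\gamma_\eps(dX).
\end{equation}
On the set $\{\J X:\|\J X\|_\infty\le L\}$, both $|\Psi|$ and the Lipschitz constant of $\Psi$ for the supremum norm are at most $\eps^{-1/8}$.
\end{proposition}

\begin{proof}
Since $b_\La^N=O(\eps\log^2\La)$, Proposition \ref{P:UV} reduces the first claim to comparing $\nu^N_{\eps,\La}$ with $\tilde\nu$. Put $K=K_{A_\La}$ and $K'=JKJ$. Given $A$, the law of $\phi_{K'}$ is
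\[
\det(1+JKJ)\,e^{-\jb{J\phi,(H_{A_\La}-H_0)J\phi}/(2\eps)}\,\gamma_{\eps,0}(d\phi).
\]
Also, $da$ is $2\pi\eps\,e^{\|a\|_{L^2}^2/(2\eps)}$ times the $a$-marginal of $\gamma_\eps$. Expanding \eqref{defY} now shows that $\tilde\nu$ arises from \eqref{defnu} by three changes. We replace $\phi_K$ by $\phi_{K'}$, we replace $I_k$ by $I_{k,t}(K')$, and we insert the indicator of $\|\J X\|_\infty\le L$. The new weight is at most $\exp(C\eps^{-1}\log^2\La)$. The old one has $L^2$ norm at most $\exp(C\eps^{-1}\log^4\La)$.

By \eqref{sup}, $\|A_\La\|_\infty\le L^{1/2}$ outside an event of probability $\exp(-cL/(\eps\log\La))$. For such $A$ we have $K,K'\in\mathcal K_{CL}$. Applying \eqref{sup} again gives $\|J\phi_{K'}\|_\infty\le L$ outside an event of the same order of probability. By \eqref{JKJ} and Lemma \ref{L:couple}, the fields and the exponents in the two weights differ by at most $\eps^{10}$ in $L^2(\PP)$, provided $k_1$ is large. By \eqref{chaos}, they differ by at most $\eps$ outside an event of probability $\exp(-\eps^{-2})$. The first claim follows from \eqref{close}.

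By Lemmas \ref{L:schatten} and \ref{L:det}, $\log\dz(H_A+1)$ has Lipschitz constant $O(L^C\log\La)$ on the given set. The same holds for $\log\det(1+JK_AJ)$. Indeed, its differential is
\[
\Tr(J\,dK_A\,J)-\Tr\big((1+JK_AJ)^{-1}(JK_AJ)(J\,dK_A\,J)\big),
\]
where $\|JR^{1/2}\|_{S_2}^2\les\log\La$ and $\Tr(JK_1J)=\int_t^\infty e^{-u}\int j_u\cdot A\,du=O(\|A\|_\infty)$. The other terms of $\Psi$ are explicit. The second claim follows for $\delta$ small.
\end{proof}

\section{Concentration around the multi-vortex manifold}\label{S:conc}

Explicitly,
\begin{gather*}
\V(A,\phi)=\frac{VB_0^2}2-\frac12\|a\|_{L^2}^2-\cT(A,\phi,\phi)+\int\Big(\frac12|A|^2|\phi|^2+\frac18(1-|\phi|^2)^2-\frac12|\phi|^2\Big),\\
\cT(A,\phi,\psi)=\int A\cdot\im(\bar\phi\nabla\psi).
\end{gather*}
Since $\dv A=0$, the form $\cT$ is symmetric in $\phi$ and $\psi$. So the derivative can be placed on either factor. In particular,
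\begin{equation}\label{hess}
\big|D^2\V(X)[v,v]-D^2\V(X')[v,v]\big|\les(1+\|X\|_\infty+\|X'\|_\infty)\|X-X'\|_\infty\|v\|_\HH^2 .
\end{equation}

\begin{lemma}\label{L:stoch}
For $w=(\beta,\psi)$, put
\[
\mathfrak n(w)=\|w\|_\X+\|\J w\|_\infty+|\cT(\beta_\La,J\psi,J\psi)|+\sup_{\|(A,0)\|_\HH\le1}|\cT(A_\La,J\psi,J\psi)| .
\]
Then $\|\mathfrak n\|_{L^2(\gamma)}\les\log\La$.
\end{lemma}

\begin{proof}
The first two terms are standard; see \eqref{sup}. For deterministic $A$, the variable $\cT(A,J\psi,J\psi)$ is the Gaussian quadratic form associated with $-JK_1J$. Its mean is $O(\|A\|_\infty)$, and its variance is $\|JK_1J\|_{S_2}^2\les\|A\|_\infty^2\log\La$. Since $\beta$ and $\psi$ are independent, each of the last two terms has second moment at most
\[
C\sum_{|p|\le\La}(1+|p|^2)^{-1}\,\E\,\cT(e_p,J\psi,J\psi)^2\les\log^2\La .\qedhere
\]
\end{proof}

Put
\[
\mathcal U_\eps=\big\{X:\ \|X-m\|_\X+\|\J(X-m)\|_\infty<\eps^{1/10}\text{ for some }m\in\M_1\big\}.
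\]

\begin{proposition}\label{P:conc}
There is $c>0$ such that, for each $\varrho\in(0,1]$ and all small $\eps$,
\[
\tilde\nu\big(\dist_\X(X,\M)\ge\varrho\big)\le e^{-(\pi N+c\varrho^2)/\eps},\qquad
\tilde\nu(\mathcal U_\eps^c)\le e^{-(\pi N+\eps^{1/4})/\eps}.
\]
\end{proposition}

\begin{proof}
Let $\Omega=\{\mathfrak n\le L\}$, so that $\gamma(\Omega)\ge\frac12$. Let $X$ satisfy the two constraints in \eqref{tnu}, and write $X=\sqrt\eps\,w+h$ with $w\in\Omega$ and $h\in\HH$. Then $\|\J h\|_\infty\le2L$.

We expand $\V(\J X)$ around $\J h$. In a term of $\cT$ in which $h$ occupies one of the last two slots, we place the derivative on $h$. The other terms of $\cT$ are controlled by $\mathfrak n(w)$. This gives
\[
|\V(\J X)-\V(\J h)|\les\sqrt\eps L^4(1+\|h\|_\HH).
\]
Put $\mathcal E(h)=\V(\J h)+\frac12\|h\|_\HH^2$. Since $|\V(\J h)|\les L^4+L^2\|h\|_\HH$, we have $\|h\|_\HH^2\les\mathcal E(h)+L^4$. Since $0\le\J\le1$, Lemma \ref{L:gap} gives
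\[
\mathcal E(h)\ge E_1(\J h)+\tfrac12\|h-\J h\|_\HH^2\ge\pi N+c\min\big(1,\dist_\HH(h,\M_1)^2\big).
\]
For $\delta$ small, these estimates yield
\begin{equation}\label{lower}
\V(\J X)+\tfrac12(1-\sqrt\eps)\|h\|_\HH^2\ge\pi N+\tfrac c2\min\big(1,\dist_\HH(h,\M_1)^2\big)-\eps^{1/3}.
\end{equation}
If $\dist_\X(X,\M)\ge\varrho$, then $\dist_\HH(h,\M_1)\ge c\varrho$ for small $\eps$. If $X\notin\mathcal U_\eps$, then $\dist_\HH(h,\M_1)\ge c\eps^{1/10}(\log\La)^{-1/2}$. Both bounds hold for every decomposition of $X$. So in \eqref{lower} we may replace $\|h\|_\HH^2$ by its infimum $\eps\,d_\Omega(X/\sqrt\eps)^2$. By \eqref{borell},
\[
\int\exp\big(\tfrac12(1-\sqrt\eps)d_\Omega^2\big)d\gamma\le\eps^{-1/2}.
\]
Since $|\Psi|\le\eps^{-1/8}$, inserting \eqref{lower} into \eqref{tnu} proves both bounds.
\end{proof}

\section{Analysis of the Gaussian measure at a vortex}\label{S:loop}

Fix $m=(A,\phi)\in\M_1$. The estimates in this section are uniform in $m$. We have
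\[
\LL_m=\LL^0+U,\qquad\LL^0=\Delta_c\oplus(H_A+1),
\]
where $U$ is bounded. Indeed, for $v=(\beta,\psi)$ with $\dv\beta=0$, integration by parts gives
\begin{equation}\label{U}
\jb{v,Uv}=\int\Big(|\phi|^2|\beta|^2+\big(|\phi|^2-\tfrac32\big)|\psi|^2+\tfrac12\re(\bar\phi^2\psi^2)-4\beta\cdot\im(\bar\psi D_A\phi)\Big)-\|P_c\beta\|_{L^2}^2 .
\end{equation}
Define
\[
Q_m(w)=D^2\V(m)[\J w,\J w]+\|P_mw\|_{L^2}^2,\qquad z_\eps(m)=e^{-\Psi(\J m)}\int e^{-Q_m/2}d\gamma .
\]
Let $\gamma_m^\eps$ be the probability measure proportional to $e^{-Q_m/2}\gamma$.

\subsection{Asymptotic behavior of the Gaussian integral}

\begin{lemma}\label{L:gauss}
\begin{itemize}
\item[(i)] For small $\eps$, the Cameron--Martin norm of $\gamma_m^\eps$ is uniformly equivalent to $\|\cdot\|_\HH$, and $\|d\gamma_m^\eps/d\gamma\|_{L^p(\gamma)}\le\La^C$ for some fixed $p>1$. Moreover, $\gamma_m^\eps$ converges weakly on $\X$ to the centered Gaussian measure with covariance $(\LL_m+P_m)^{-1}$.
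\item[(ii)] We have $z_\eps(m)\to z(m):=e^{-\frac\kappa2\int B^2}\dz(H_A+1)^{-1}e^{-\Theta/2}$, where
\[
\Theta=\lim_{u\to0}\Big(\ld_u(\LL_m+P_m)-\ld_u(\LL^0)+12\pi Nc_u\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $Q_m(w)=\jb{w,\mathsf B_\eps w}_\HH$. The form $D^2\V(m)$ is compact on $\HH$, and $\J\to1$ strongly. Hence $1+\mathsf B_\eps$ converges in norm to the operator that represents $\LL_m+P_m$, which is strictly positive by Lemma \ref{L:gap}. This gives the equivalence of norms. It also gives weak convergence, since the embedding $\HH\subset\X$ is Hilbert--Schmidt. Moreover $\|\mathsf B_\eps\|_{S_2}^2\les\log\La$. For $p>1$ close to $1$, therefore,
\[
\|d\gamma^\eps_m/d\gamma\|_{L^p}^p=\det(1+\mathsf B_\eps)^{p/2}\det(1+p\mathsf B_\eps)^{-1/2}\le e^{C\|\mathsf B_\eps\|_{S_2}^2}\le\La^C .
\]

For (ii), put
\[
C_\eps=\Delta_c^{-1}\oplus R^{1/2}(1+JK_AJ)^{-1}R^{1/2},\qquad U_\eps=\J U\J+P_m,\qquad C_0=(\LL^0)^{-1}.
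\]
Then
\[
\int e^{-Q_m/2}d\gamma=\det(1+JK_AJ)^{-1}\det(1+C_\eps U_\eps)^{-1/2}.
\]
By \eqref{JKJ}, $C_\eps\to C_0$ in trace norm. Also $U_\eps\to U+P_m$ strongly. Hence
\[
\log\det(1+C_\eps U_\eps)=\log\dtwo\big(1+C_0(U+P_m)\big)+\Tr(C_0U_\eps)+o(1).
\]
The third and fourth terms of \eqref{U} do not contribute to the trace. By \eqref{sigma} and the proof of Lemma \ref{L:couple},
\[
\Tr(C_0U_\eps)=\sigma_\La\int|\phi|^2+c_t\int(2|\phi|^2-3)+\vartheta+o(1),
\]
where
\[
\vartheta=\sigma_*\int|\phi|^2+\int(2|\phi|^2-3)\,\omega_{A,1}+2\Big(\frac{\|\phi\|_{L^2}^2}V-1\Big)+\Tr(C_0P_m).
\]
By \eqref{sigma} and \eqref{omegaA}, the same constant appears in
\[
\Tr\big((U+P_m)C_0e^{-u\LL^0}\big)\doteq3c_u\int(|\phi|^2-1)+\vartheta=-12\pi Nc_u+\vartheta .
\]
Thus Lemma \ref{L:ld} gives
\[
\log\det(1+C_\eps U_\eps)=\Theta+\sigma_\La\int|\phi|^2+c_t\int(2|\phi|^2-3)+o(1).
\]
Finally, $\Psi(\J m)=\Psi(m)+o(1)$, because $\|\J m-m\|_{C^1}\les\La^{-1}$ and $\Psi$ is $O(\log\La)$-Lipschitz on bounded subsets of $C^1$. The divergent terms cancel against those of \eqref{Psi}. Since $1-|\phi|^2=2B$, this proves (ii).
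\end{proof}

\subsection{Reduction to a scalar determinant}

Define $\Jac(m)$ by requiring that $dm$ be $\Jac(m)$ times the product of $d\vol$ and arc length on the circle of constant phases. This circle has length $2\pi\|\phi\|_{L^2}$.

\begin{proposition}\label{P:scalar}
We have
\[
z(m)=\frac{\sqrt V}{\|\phi\|_{L^2}\Jac(m)}\cdot\frac{\W(m)}{\dz(1-\Delta)} .
\]
\end{proposition}

\begin{proof}
We work with all variations $(\beta,\psi)$. Let $P_L$ be the orthogonal projection onto the pairs $(\nabla g,0)$. Let $P_\cG=\cG\sG^{-1}\cG^*$ and $P_\cN$ be the orthogonal projections onto the range of $\cG$ and onto $\cN$. By Lemma \ref{L:lin},
\begin{equation}\label{split}
e^{-u(\cS^*\cS+\cG\cG^*)}=P_\cN+\cS^*\sT^{-1}e^{-u\sT}\cS+\cG\sG^{-1}e^{-u\sG}\cG^*,\qquad u\ge0 .
\end{equation}
The operator $\cS P_L$ is bounded, and $SS^*=\sT-\cS P_L\cS^*>0$. Lemma \ref{L:ld} and the case $u=0$ of \eqref{split} give
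\begin{equation}\label{s1}
\ld_u(SS^*)\doteq\ld_u(\sT)+\log\dtwo\big(P_L(P_\cG+P_\cN)P_L\big)-\Tr\big(P_L\cS^*\sT^{-1}e^{-u\sT}\cS P_L\big),
\end{equation}
where the determinant is taken on the range of $P_L$. We evaluate the last two terms.

\smallskip
\emph{Step 1: the trace.} The projection $P_L$ commutes with $(-\Delta)\oplus H_A$. We apply Duhamel's formula to first order, with error $O(u)$ in trace norm. By Lemma \ref{L:lin},
\[
\Tr\big(P_Le^{-u(\cS^*\cS+\cG\cG^*)}\big)\doteq\Tr e^{u\Delta}-1-\frac1{4\pi}\int|\phi|^2\doteq\Tr e^{-u\sG}-1 .
\]
Also $\cG^*P_L\cG=-\Delta=\sG-|\phi|^2$. Hence \eqref{split} gives
\begin{equation}\label{s2}
\Tr\big(P_L\cS^*\sT^{-1}e^{-u\sT}\cS P_L\big)\doteq\Tr\big(|\phi|^2\sG^{-1}e^{-u\sG}\big)-1-\Tr(P_LP_\cN).
\end{equation}

\smallskip
\emph{Step 2: the gauge directions.} Identify the range of $P_L$ with the functions of mean zero through $\nabla(-\Delta)^{-1/2}$. Then $P_LP_\cG P_L$ is the compression of $\Xi=\Delta_c^{1/2}\sG^{-1}\Delta_c^{1/2}$ to these functions. In particular, it is invertible. For the normalized constant $e$ we have $\jb{e,\Xi^{-1}e}=\|\phi\|_{L^2}^2/V$ and $\jb{e,\Xi e}=\Tr(P_c\sG^{-1})$. By Cramer's rule,
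\[
\log\dtwo(P_LP_\cG P_L)=\log\dtwo\Xi+\log\frac{\|\phi\|_{L^2}^2}V+\Tr(P_c\sG^{-1})-1 .
\]
Lemma \ref{L:ld}, applied to $\sG$ and its perturbation $P_c-|\phi|^2$, turns this into
\begin{equation}\label{s3}
\log\dtwo(P_LP_\cG P_L)\doteq\ld_u(\Delta_c)-\ld_u(\sG)+\Tr\big(|\phi|^2\sG^{-1}e^{-u\sG}\big)+\log\frac{\|\phi\|_{L^2}^2}V-1 ,
\end{equation}
where $\Delta_c$ acts on real functions.

\smallskip
\emph{Step 3: the moduli directions.} For $h\in\cN$, let $g_h$ be the element of least norm in the range of $\cG$ with $P_Lg_h=P_Lh$. Then $h-g_h\in T_m\M$ is orthogonal to $(0,i\phi)$ and represents the same tangent vector to $M_N$ as $h$. Moreover,
\[
\|h-g_h\|_{L^2}^2=\|h\|_{L^2}^2+\jb{P_Lh,(P_LP_\cG P_L)^{-1}P_Lh}.
\]
The determinant of this quadratic form on $\cN$ is $\Jac(m)^2$. The formula for a finite rank perturbation of a determinant therefore gives
\begin{equation}\label{s4}
\log\dtwo\big(P_L(P_\cG+P_\cN)P_L\big)=\log\dtwo(P_LP_\cG P_L)+\log\Jac(m)^2-\Tr(P_LP_\cN).
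\end{equation}

\smallskip
\emph{Step 4: conclusion.} As real operators, $\ld_u(\sT)=\ld_u(\sG)+2\ld_u(\sH)$. Combining \eqref{s1}--\eqref{s4} gives
\[
\ld_u(SS^*)\doteq\ld_u(\Delta_c)+2\ld_u(\sH)+\log\frac{\Jac(m)^2\|\phi\|_{L^2}^2}V .
\]
The operators $\LL_m=S^*S$ and $SS^*$ have the same nonzero spectrum. The gauge block of $\LL^0$ has the spectrum of the scalar operator $\Delta_c$ and one more eigenvalue $1$. Thus
\begin{align*}
\ld_u(\LL_m+P_m)&=\ld_u(SS^*)-4\pi(2N+1)c_u,\\
\ld_u(\LL^0)&=\ld_u(\Delta_c)-4\pi c_u+2\ld_u(H_A+1).
\end{align*}
By \eqref{ldzeta}, $\ld_u(\sH)-\ld_u(H_A+1)\doteq\log\frac{\dz\sH}{\dz(H_A+1)}-2\pi Nc_u$. The multiples of $c_u$ in $\Theta$ cancel, and
\[
\Theta=2\log\frac{\dz\sH}{\dz(H_A+1)}+\log\frac{\Jac(m)^2\|\phi\|_{L^2}^2}V .
\]
Inserting this in Lemma \ref{L:gauss}(ii) proves the proposition.
\end{proof}

\section{Change of coordinates}\label{S:coord}

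\begin{proposition}\label{P:laplace}
Let $G$ be bounded and continuous on $\X\times\X$. Then
\begin{align*}
&\lim_{\eps\to0}(2\pi\eps)^{N-\frac12}e^{\pi N/\eps}\int G\Big(\pr(X),\frac{X-\pr(X)}{\sqrt\eps}\Big)\tilde\nu(dX)\\
&\qquad=\frac{2\pi\sqrt V}{\dz(1-\Delta)}\int_{M_N}\W\,d\vol\cdot\iint G(m,v)\,\mu_m(dv)\,\tilde\varsigma_N(dm).
\end{align*}
\end{proposition}

\begin{proof}
We may assume $G\ge0$. By Proposition \ref{P:conc}, we may restrict the integral to $\mathcal U_\eps$.

\smallskip
\emph{Step 1: collective coordinates.} We insert \eqref{FP} under the integral, in the manner of Faddeev and Popov. For each $m$ we then substitute $X=m+\sqrt\eps\,w$. Let $F_m$ be the polynomial defined by
\[
\frac1\eps\Big(\V(\J m+\sqrt\eps\J w)+\frac12\|m\|_\HH^2+\sqrt\eps\jb{m,w}_\HH\Big)
=\frac{\pi N}\eps+\frac12D^2\V(m)[\J w,\J w]+F_m(w).
\]
By the Cameron--Martin formula, the expression under the limit equals $o(1)$ plus $1+o(1)$ times
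\begin{equation}\label{main}
\int_{\M_1}z_\eps(m)\int_{\mathcal A_m}G\Big(\pr(X),\frac{X-\pr(X)}{\sqrt\eps}\Big)e^{-F_m(w)-\Psi(\J X)+\Psi(\J m)}\,\gamma_m^\eps(dw)\,dm .
\end{equation}
Here $\mathcal A_m$ is the event that $X\in\mathcal U_\eps$, $a(X)\in\F$ and $\|X-m\|_\X\le\delta_0$. The constraint $\|\J X\|_\infty\le L$ is automatic on $\mathcal U_\eps$. All norms are equivalent on the compact manifold $\M_1$. Hence $\mathcal A_m$ is contained in the convex set
\[
\mathcal C=\{w:\sqrt\eps\|\J w\|_\infty\le C\delta_0\}.
\]

\smallskip
\emph{Step 2: typical fields.} We expand $F_m$ in powers of $w$, using $E_1(m)=\pi N$ and $D\V(m)=-\jb{m,\cdot}_\HH$. Since $\|\J m-m\|_{C^1}\les\La^{-1}$, the constant term is $O(\eps^{-1}\La^{-1})$. The linear term has $L^2(\gamma)$ norm $O(\eps^{-1/2}\La^{-1})$. By Lemma \ref{L:stoch} and \eqref{sup}, the quadratic term has norm $O(\La^{-1}\log^C\La)$, and the remaining terms have norm $O(\sqrt\eps\log^C\La)$. Thus
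\[
\|F_m\|_{L^2(\gamma)}+\big\|\|\nabla F_m\|_\HH\big\|_{L^2(\gamma)}\les\sqrt\eps\log^C\La .
\]
Put
\[
\Omega_m=\big\{|F_m|+\|\nabla F_m\|_\HH\le\eps^{1/4},\ \ \|w\|_\X+\|\J w\|_\infty\le L\big\}\subset\mathcal C .
\]
By \eqref{chaos}, $\gamma(\Omega_m^c)\le\exp(-\eps^{-c})$. By Lemma \ref{L:gauss}(i) and H\"older's inequality, $\gamma_m^\eps(\Omega_m)\to1$ uniformly in $m$. On $\Omega_m$, the exponent in \eqref{main} is $O(\eps^{1/4})$ by Proposition \ref{P:approx}. If $a(m)\notin\partial\F$, then $\ind_{\mathcal A_m}=\ind_\F(a(m))$ on $\Omega_m$ for small $\eps$.

\smallskip
\emph{Step 3: uniform integrability.} Let $w\in\mathcal C$, and write $w=w'+h$ with $w'\in\Omega_m$ and $h\in\HH$. By \eqref{hess}, $|D^2F_m[h,h]|\le C\delta_0\|h\|_\HH^2$ on $\mathcal C$. Taylor's formula at $w'$ and the Lipschitz bound on $\Psi$ give
\[
|F_m(w)|+|\Psi(\J X)-\Psi(\J m)|\le C\eps^{1/4}(1+\|h\|_\HH)+C\delta_0\|h\|_\HH^2 .
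\]
Take the infimum over $h$, and apply Borell's inequality for $\gamma_m^\eps$. If $\delta_0$ is small, the exponential in \eqref{main}, restricted to $\mathcal C$, is bounded in $L^2(\gamma_m^\eps)$ uniformly in $m$ and $\eps$. So the inner integrals in \eqref{main} are uniformly bounded, and the contribution of $\Omega_m^c$ tends to $0$.

\smallskip
\emph{Step 4: the limit.} On $\Omega_m$, Lemma \ref{L:tube} gives
\[
\pr(X)=m+O(\sqrt\eps L),\qquad\frac{X-\pr(X)}{\sqrt\eps}=(1-P_m)w+O(\sqrt\eps L^2)\qquad\text{in }\X .
\]
By Lemma \ref{L:gauss}(i), the law of $(1-P_m)w$ converges to $\mu_m$. By Lemma \ref{L:gap}(iii) and dominated convergence, \eqref{main} tends to
\[
\int_{\M_0}z(m)\int G(m,v)\,\mu_m(dv)\,dm .
\]
By Proposition \ref{P:scalar} and the definition of $\Jac$, this is the stated limit.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

Taking $G=1$ in Proposition \ref{P:laplace} and using Proposition \ref{P:approx}, we obtain
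\begin{equation}\label{total}
\hat\nu^N_\eps(\X)=(1+o(1))\,(2\pi\eps)^{\frac12-N}e^{-\pi N/\eps}\,\frac{2\pi\sqrt V}{\dz(1-\Delta)}\int_{M_N}\W\,d\vol .
\end{equation}
Here the additive error $\exp(-\eps^{-1-\delta/2})$ is negligible. The integral is finite and positive, since $\W$ is continuous and positive by Lemma \ref{L:det}.

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{total}, $\hat\nu^N_\eps\ne0$ for small $\eps$. So Proposition \ref{P:UV} shows that $\rho^N_\eps$ exists and is the normalization of $\hat\nu^N_\eps$. By Lemma \ref{L:det}, the limit $\mathcal Z^N_\eps$ exists as well, and
\begin{equation}\label{ratio}
\mathcal Z^N_\eps=e^{O(\eps)}\,\frac{\hat\nu^N_\eps(\X)}{\hat\nu^0_\eps(\X)} .
\end{equation}
By Proposition \ref{P:approx}, for small $\eps$,
\[
\hat\nu^N_\eps\big(\dist_\X(X,\M)\ge\varrho\big)\le2\tilde\nu\big(\dist_\X(X,\M)\ge\varrho/2\big)+\exp(-\eps^{-1-\delta/2}).
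\]
Proposition \ref{P:conc} and \eqref{total} give the concentration estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Proposition \ref{P:laplace} proves the statement for the normalization of $\tilde\nu$. By Proposition \ref{P:approx} and \eqref{total}, that measure is at Prokhorov distance $O(\eps^{3/4})$ from $\rho^N_\eps$. Both measures concentrate near $\M_1$, where the map $X\mapsto(\pr(X),\eps^{-1/2}(X-\pr(X)))$ is $O(\eps^{-1/2})$-Lipschitz. Their images under this map therefore have the same weak limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The quotient map $\M\to M_N$ is continuous, so Theorem \ref{T2} gives the convergence in (i). The measure $\varsigma_N$ has a continuous positive density with respect to any smooth volume form on the compact manifold $\mathrm{Sym}^N\T$. Local coordinates on this manifold are the elementary symmetric functions of each cluster of centers. Their real Jacobian with respect to the centers is the product of $|z_i-z_j|^2$ over the pairs in each cluster. This proves (i).

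For $N=0$, the space $M_0$ is a point, and there $\W=1$. Inserting \eqref{total} for the sectors $N$ and $0$ into \eqref{ratio} proves (ii).
\end{proof}

\end{document}
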